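\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fU}{\mathfrak U}
\newcommand{\ii}{{\rm i}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\ms}{SS}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
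\title[On monodromy of derived categories]{On monodromy of derived categories of Calabi--Yau complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mirror symmetry predicts that the fundamental group of a family of smooth Calabi--Yau varieties acts on the derived category of the mirror. We construct such an action for every Batyrev--Borisov mirror pair and for the family of all smooth complete intersections, including those tangent to the toric boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Homological Mirror Symmetry \cite{Kon} identifies the derived category of a Calabi--Yau manifold $X$ with the Fukaya category of its mirror $Y$. A loop of complex structures on $Y$ gives a symplectomorphism. So, as Kontsevich observed, the fundamental group of the space of smooth $Y$ should act on $D^b(X)$. For complete intersections in toric varieties this prediction was first studied by Horja \cite{Ho}.

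\medskip
On Grothendieck groups the expected family of categories is governed by GKZ hypergeometric systems. The conjectures of Borisov and Horja \cite{BH} on these systems were proved in rank two by Borisov, Han and Wang \cite{BHW}, and in general in \cite{BHan,Han}. The paper \cite{BHW} ends by asking for the categories themselves. Our goal is to construct them for compact Calabi--Yau varieties. Here the natural parameter space is larger than the complement of the GKZ discriminant, so the monodromy has to satisfy additional relations.

\medskip
We use the language of \cite{BB}. Let $N$ and $M$ be dual lattices, and let $C\subset N_\R$ and $C^\vee\subset M_\R$ be dual reflexive Gorenstein cones. This means that they are generated by lattice points on which some $\deg\in M$, respectively $\deg^\vee\in N$, equals one. Fix lattice points $v_1,\dots,v_n\in C$ of degree one that generate the cone $C$. For $x\in\C^n$ put $f_x=\sum_i x_i\chi^{v_i}$. We call $f_x$ \emph{nondegenerate} if its restriction to each torus orbit of positive dimension in $\Spec\C[C\cap N]$ has no critical points. We fix a nondegenerate function $g$ on $\Spec\C[C^\vee\cap M]$ whose monomials have degree one.

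\medskip
By a triangulation of $C$ or $C^\vee$ we mean a projective simplicial subdivision whose rays pass through lattice points of degree one. For $C$ these are taken among the $v_i$. A triangulation $\Sigma$ of $C$ gives a toric Deligne--Mumford stack $\PP_\Sigma$ with divisors $D_i$, and $g$ is a function on it. Let $\C^*$ act through $\deg^\vee$, and let $\cD_\Sigma$ be the idempotent completion of
\[
D^b\big([g^{-1}(0)/\C^*]\big)\big/\operatorname{Perf}\big([g^{-1}(0)/\C^*]\big).
\]
We also fix a triangulation $\Sigma^\vee$ of $C^\vee$. The \emph{core} of a toric stack that is proper over an affine toric cone is the fiber over the vertex. Define the Zariski open set
\[
U^{sm}=\{x\in\C^n:\ f_x\text{ has no critical points on }\PP_{\Sigma^\vee}\text{ outside the core}\}.
\]

\medskip
For a Batyrev--Borisov mirror pair, $\Sigma$ and $\Sigma^\vee$ can be chosen so that $\PP_\Sigma$ and $\PP_{\Sigma^\vee}$ are sums of line bundles over projective toric stacks, and $g$ and $f_x$ are linear on the fibers. They then define Calabi--Yau complete intersections $X$ and $Y_x$. In this case $\cD_\Sigma\cong D^b(X)$ by \cite{Is,Shi,Hi}, and $U^{sm}$ is exactly the set of $x$ for which $Y_x$ is a smooth stack of the expected dimension.

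\medskip
If $\Sigma$ is defined by heights $\psi\in\R^n$, then $x_\Sigma=(e^{-s\psi_i})$ with $s\gg0$ is a point of $U^{sm}$ near the corresponding large radius limit. The prediction takes the following form.

\begin{conjecture}\label{conj}
To each homotopy class of paths in $U^{sm}$ from $x_\Sigma$ to $x_{\Sigma'}$ one can assign an isomorphism class of equivalences $\cD_\Sigma\to\cD_{\Sigma'}$, compatibly with composition, so that
\begin{enumerate}
\item the loop at $x_\Sigma$ that rotates $x_k$ once gives the tensor product with $\cO(-D_k)$;
\item for adjacent triangulations, the path across the wall described in Section \ref{equiv} gives a window equivalence in the sense of \cite{HL}.
\end{enumerate}
\end{conjecture}

\begin{theorem}\label{main}
Conjecture \ref{conj} holds. In particular, for every Batyrev--Borisov mirror pair, the fundamental group of the space of all smooth $Y_x$ acts on $D^b(X)$.
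\end{theorem}

For example, the fundamental group of the space of all nonsingular quintic forms in five variables acts on the derived category of the mirror quintic, for every nondegenerate member of the Dwork pencil. Throughout, an action is a homomorphism to the group of isomorphism classes of autoequivalences. We do not prove that the induced action on $K$-theory agrees with the monodromy of periods along every loop; see Section \ref{future}.

\medskip
Equivalences between different $\cD_\Sigma$ were constructed by Favero and Kelly \cite{FK}. Actions of fundamental groups are known for quasi-symmetric weights \cite{HLS,SV1} and for toric Calabi--Yau surfaces, see \cite{BHH}. \v Spenko and Van den Bergh \cite{SV2}, building on \cite{GS,Zh}, showed that the fundamental group of the nondegenerate locus acts on the derived category of the toric boundary of $\PP_\Sigma$. Homological Mirror Symmetry has been proved over Novikov fields for many hypersurfaces \cite{She,GHHPS}. Theorem \ref{main} has no restriction on the cones and holds over $\C$ for every nondegenerate $g$.

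\medskip
The main point is the passage from nondegenerate $f_x$ to all smooth $Y_x$. The GKZ discriminant has components $\nabla_F$ indexed by faces of $C$. Along many of them $Y_x$ stays smooth and merely becomes tangent to a toric stratum. For the quintic this happens for every proper face. Aspinwall, Plesser and Wang \cite{APW} proposed that the monodromy around $\nabla_F$ is controlled by a toric stack transversal to $F$. We show that this monodromy is trivial unless $g$ has a critical point on the core of that stack. The key step is a duality of vanishing cycles, which shows that such a critical point forces $Y_x$ to be singular.

\medskip
The paper is organized as follows. Section \ref{param} enlarges the nondegenerate locus by its toric degenerations. Section \ref{sheaves} builds a family of categories of sheaves over the enlarged space. In Section \ref{equiv} we turn it into equivalences of the categories $\cD_\Sigma$ and verify (1) and (2). Section \ref{duality} contains the duality of vanishing cycles, and Section \ref{proof} the proof of Theorem \ref{main}. Section \ref{future} lists some open questions.

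\section{The parameter space and its toric degenerations}\label{param}

In this section, we describe $f_x$ in action-angle coordinates, where toric degenerations become uniform limits. Here and in Section \ref{sheaves} the $v_i$ need not span $N_\R$, so the results also apply to subsets of the $v_i$. We write $|p|=\deg p$ and $\Delta=C\cap\{|p|=1\}$. We identify a face, or a cell of a subdivision, with its set of indices.

\smallskip
For $h\in\R^n$ and $p\in C$, let $\rho(p,h)$ be the unique minimizer of
\begin{equation}\label{entropy}
\sum_i\rho_i(\log\rho_i+h_i)\qquad\text{subject to}\quad\rho_i\ge0,\quad\sum_i\rho_iv_i=p.
\end{equation}
It is continuous, and homogeneous of degree one in $p$. If $p$ is in the relative interior of a face $F$, then $\rho_i=e^{\langle u,v_i\rangle-h_i}$ for $i\in F$ and some $u\in M_\R$, and $\rho_i=0$ otherwise. Conversely, every vector of this form is a minimizer. This is the usual inverse of the toric moment map.

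\begin{lemma}\label{lip}
The map $\rho$ is Lipschitz on $\Delta\times\R^n$.
\end{lemma}
\begin{proof}
We work in the span of the $v_i$ and in the interior of $C$. Put $B=\sum\rho_i\,v_i\otimes v_i$ and $J(q)=(\rho_i\langle B^{-1}q,v_i\rangle)_i$. Differentiation gives
\[
d\rho=J\Big(dp+\sum_i\rho_iv_i\,dh_i\Big)-(\rho_i\,dh_i)_i.
\]
By the Cauchy--Binet formula, $J(q)$ is a convex combination of the coordinate vectors of $q$ in the bases $I\subset\{v_i\}$, with weights proportional to $\det(I)^2\prod_{i\in I}\rho_i$. So $J$ is bounded.
\end{proof}

For $x\in(\C^*)^n$ with $x_i=e^{-h_i+\ii\alpha_i}$, define $y_x:M_\R\times C\to\C^n$ by
\[
y_x(\theta,p)=\big(\rho_i(p,h)\,e^{\ii(\langle\theta,v_i\rangle+\alpha_i)}\big)_i.
\]
Its nonzero values are the vectors $(x_iz^{v_i})_{i\in F}$, extended by zero, where $F$ is a face and $z$ is a point of the torus.

Let $\cP$ be the polyhedral subdivision defined by heights $\psi\in\R^n$. Its cells are the sets $Q=\{i:\ell(v_i)=\psi_i\}$, where $\ell$ is linear and $\ell(v_i)\le\psi_i$ for all $i$. As $s\to+\infty$, any limit point of $\rho(p,h+s\psi)$ minimizes $\sum\rho_i\psi_i$, so it is supported on a cell containing $p$. Among such vectors it minimizes \eqref{entropy}. Hence the limit
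\[
y_{\cP,x}=\lim_{s\to+\infty}y_{xe^{-s\psi}}
\]
exists, and over each cell $Q$ it is the map $y_x$ for the points $(v_i)_{i\in Q}$. By Lemma \ref{lip} the convergence is uniform for $p\in\Delta$ and $x$ in a compact set. For a triangulation $\Sigma$ the limit depends only on $\alpha$. We denote it by $y_{\Sigma,\alpha}$ and put $y_\Sigma=y_{\Sigma,0}$.

\begin{definition}
Let $y$ be in the closure of the set of maps $y_x$, for uniform convergence on $M_\R\times\Delta$. Put $W=\sum_iy_i$ and
\[
c(y)=\inf\Big\{|W(\theta,p)|:\ p\in\Delta,\ \ \sum_iy_i(\theta,p)\,v_i=W(\theta,p)\,p\Big\},
\]
with $\inf\emptyset=1$. Let $\fU$ be the space of those $y$ for which $c(y)>0$.
\end{definition}

All these maps are $2\pi M$-periodic in $\theta$, so $c$ is lower semicontinuous by compactness. Applying $\deg$, we see that $c(y)=0$ if and only if some nonzero value of $y$ satisfies $\sum y_iv_i=0$. Thus $y_x\in\fU$ if and only if $f_x$ is nondegenerate, and $y_{\cP,x}\in\fU$ if and only if the part of $f_x$ on each cell is nondegenerate. For a triangulation, the equation in the definition forces $y_i=W\rho_i$, so $c(y_{\Sigma,\alpha})=1$.

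\section{A family of categories of sheaves}\label{sheaves}

In this section, we attach a category to each point of $\fU$ and define parallel transport. We use the translation functors of Tamarkin \cite{Ta}. The use of a gap between microsupports is close in spirit to the work of Nadler and Shende \cite{NS}.

\smallskip
A sheaf means an object of the unbounded derived category of sheaves of $\C$-vector spaces on $M_\R$. Its microsupport $\ms$ lies in $M_\R\times N_\R$, with coordinates $(\theta,p)$. All subsets of this space and all isotopies of it will be homogeneous in $p$ and $2\pi M$-periodic in $\theta$. Let $T_c$ be the translation by $c\cdot\deg\in M_\R$. We use the following standard facts, see \cite{Ta,GKS,GV,Kuo}.
\begin{enumerate}
\item[(S1)] For closed $K$, the category $\Sh_K$ of sheaves with microsupport in $K$ is closed under limits and colimits. Its inclusion has a left adjoint $\iota_K^*$.
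\item[(S2)] On sheaves with microsupport in $\{\deg p\ge0\}$ there are natural maps $\tau:T_c\to T_{c'}$ for $c\le c'$, and $\cF=\operatorname{colim}_{c\downarrow0}T_{-c}\cF$.
\item[(S3)] A Hamiltonian isotopy $\varphi_t$ of the complement of the zero section gives equivalences $\cF\mapsto\cF_t$ that move microsupports by $\varphi_t$.
\item[(S4)] Let $\cG\in\Sh_K$ and $\cF\in\Sh_{K'}$. If $K$ and $\varphi_t(K')$ are disjoint off the zero section for all $t$, then the groups $\Hom(\cG,\cF_t)$ are isomorphic, naturally in $\cF$ and $\cG$. For the isotopy $T_c$ the isomorphisms are induced by $\tau$.
\end{enumerate}
The last fact is usually stated on a compact manifold. Our version follows by applying it to $\pi_!\cG$ and $\pi_*\cF$, where $\pi:M_\R\to M_\R/2\pi M$.

\smallskip
Let $y\in\fU$. Let $r$ be the nearest point retraction of the hyperplane $|p|=1$ onto $\Delta$. We extend $W$ to $\deg p>0$ by $W(\theta,p)=|p|\,W(\theta,r(\hat p))$, where $\hat p=p/|p|$. A sheaf is \emph{admissible} if, off the zero section, its microsupport lies in a closed set contained in the sector
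\[
\{\deg p>0,\ W\ne0,\ |\arg W|<1/10\}.
\]
We have $W(\theta+c\deg,p)=e^{\ii c}W(\theta,p)$. Suppose that $\cF$ and $\cG$ are admissible, with $|\arg W|\le\delta_1$ and $|\arg W|\le\delta_2$ on their microsupports. Then by (S4),
\begin{equation}\label{gap}
\Hom(\cF,T_c\cG)\ \text{ is independent of }\ c\in(\delta_1+\delta_2,\ 2\pi-\delta_1-\delta_2).
\end{equation}

\begin{definition}
The objects of the category $\cC_y$ are the admissible sheaves, and the morphisms from $\cF$ to $\cG$ are the elements of $\Hom(\cF,T_{1/2}\cG)$. The identity is $\tau$. A composite of two morphisms lands in $T_1$ and is brought back to $T_{1/2}$ by \eqref{gap}. We also put
\[
K_y=\{(\theta,p)\in M_\R\times C:\ W(\theta,p)\text{ is real and at least }c(y)|p|\}.
\]
\end{definition}

\begin{lemma}\label{isotopy}
If an isotopy moves a closed set containing $\ms(\cF)$ within the sector, then $\cF_t\cong\cF$ in $\cC_y$, naturally in $\cF$.
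\end{lemma}
\begin{proof}
For admissible $\cG$ and $c\in\{1/2,1\}$, the groups $\Hom(T_{-c}\cG,\cF_t)$ are independent of $t$ by (S4). Morphisms of $\cC_y$ act on them through maps of sheaves in the first argument. So all $\cF_t$ represent the same functor on $\cC_y$.
\end{proof}

For $\eta>0$ let $K_y^\eta$ be the closed set given by
\[
\operatorname{dist}(\hat p,\Delta)\le\eta,\qquad|\arg W|\le\eta,\qquad|W|\ge(c(y)-\eta)|p|.
\]

\begin{lemma}\label{flow}
Let $K\subset M_\R\times C$ be closed and, off the zero section, contained in the sector. For every $\eta>0$ there is a Hamiltonian isotopy that moves $K$ into $K_y^\eta$ within the sector.
\end{lemma}
\begin{proof}
We approximate $y$ by a smooth model on a larger cone. Choose real points $v_{n+1},\dots,v_{n'}$ of degree one whose convex hull contains a neighborhood of $\Delta$ in the hyperplane $|p|=1$. For a large integer $k$, choose $x=(e^{-h_i+\ii\alpha_i})$ with $\|y_x-y\|\le1/k$. Put $\|h\|=\max_{i\le n}|h_i|$, and give all the new points the height $H=k(1+\|h\|)$.

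Let $\rho_i=e^{\langle u,v_i\rangle-h_i}$ be the minimizer for all $n'$ points. In the interior of the larger cone $u$ is a smooth function of $p$. With $B=\sum_{i\le n'}\rho_i\,v_i\otimes v_i$ we have $du=B^{-1}dp$ and $B^{-1}p=\deg$. Put
\[
\tilde y_i=\rho_ie^{\ii(\langle\theta,v_i\rangle+\alpha_i)}\ \ (i\le n),\qquad
\tilde W=\sum_{i\le n}\tilde y_i=|p|\,w\,e^{\ii\vartheta},\qquad
b=\sum_{i>n}\rho_i(\hat p).
\]
The vector $\tilde y$ is the value of $y_x$ at $(\theta,\sum_{i\le n}\rho_iv_i)$. Lemma \ref{lip} therefore gives
\begin{equation}\label{close}
\operatorname{dist}(\hat p,\Delta)=O(b),\qquad\tilde y(\theta,\hat p)=y(\theta,r(\hat p))+O(b+1/k),
\end{equation}
with constants independent of $k$.

Write $\tilde W^{-1}\sum_{i\le n}\tilde y_iv_i=a=a'+\ii a''$. Then $\deg a=1$ and $d\log\tilde W=\langle du+\ii\,d\theta,a\rangle$. The flow of the Hamiltonian $-|p|\vartheta$ is
\[
\dot p=|p|\,a',\qquad\dot\theta=-\vartheta\deg-|p|B^{-1}a''.
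\]
Substitution gives
\begin{equation}\label{mono}
\dot\vartheta=-\vartheta,\qquad\frac{d\hat p}{dt}=a'-\hat p,\qquad\frac{d}{dt}\log w=|p|\,\|a-\hat p\|^2_{B^{-1}}.
\end{equation}

We check that the trajectories stay near $\Delta$. Let $E(\hat p)=\langle u(\hat p),\hat p\rangle$ be the minimal value in \eqref{entropy} for the $n'$ points. Then
\[
E\ge bH-\|h\|-\log n',
\]
and $E\le\|h\|$ on $\Delta$. So $b=O(1/k)$ on $\Delta$. By \eqref{close}, there are $w_0\in(0,1)$ and $\delta<1/10$ such that $w\ge w_0$ and $|\vartheta|\le\delta$ on $K$ for all large $k$. By \eqref{mono} these inequalities persist along the flow. Since $dE=\langle u(\hat p),d\hat p\rangle$, we get, evaluating at $\hat p$,
\[
\dot E=\operatorname{Re}\frac{\sum_{i\le n}\tilde y_i(\log\rho_i+h_i)}{\tilde W}-E\ \le\ E_0-E,\qquad E_0=\frac{n+\|h\|}{w_0}.
\]
Thus the set $\mathcal N=\{E\le E_0,\ w\ge w_0,\ |\vartheta|\le\delta\}$ contains $K$ and is preserved by the forward flow. On it $b=O(1/k)$. In particular, modulo scaling and periods, it is a compact subset of the domain of the Hamiltonian. We cut off the Hamiltonian outside a neighborhood of $\mathcal N$.

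For large $k$, no point of $\mathcal N$ satisfies both $a=\hat p$ and $w\le c(y)-\eta/2$. Otherwise \eqref{close} would give, in the limit, a point contradicting the definition of $c(y)$. By \eqref{mono} and compactness, after a finite time we have $w\ge c(y)-\eta/2$ and $|\vartheta|\le\eta/2$ on the image of $\mathcal N$. Finally $|\tilde W-W|=O(|p|/k)$ on $\mathcal N$, which gives the assertions for $W$.
\end{proof}

\begin{proposition}\label{skeleton}
The functor $\Sh_{K_y}\to\cC_y$ is fully faithful. Its essential image contains every admissible $\cF$ with $\ms(\cF)\subset M_\R\times C$.
\end{proposition}
\begin{proof}
The first claim follows from (S2) and from \eqref{gap} with $\delta_1=\delta_2=0$.

For the second, take a small $\eta_0$ and put $\eta_j=4^{-j}\eta_0$. By Lemmas \ref{isotopy} and \ref{flow}, $\cF$ is isomorphic in $\cC_y$ to sheaves $\cF_j$ with microsupport in $K_y^{\eta_j}$. Put $\cG_j=T_{-2\eta_j}\cF_j$. Since $2\eta_j-2\eta_{j+1}>\eta_j+\eta_{j+1}$, by \eqref{gap} the isomorphisms $\cF_j\cong\cF_{j+1}$ come from maps of sheaves $\cG_j\to\cG_{j+1}$.

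Let $\cG$ be the homotopy colimit. By (S1) its microsupport lies in $\bigcap_jK_y^{3\eta_j}=K_y$. For admissible $\mathcal H$, the complex $R\Hom(\cG,T_{1/2}\mathcal H)$ is the limit of the complexes $R\Hom(\cG_j,T_{1/2}\mathcal H)$, and all transition maps are quasi-isomorphisms. So $\cG\cong\cG_0\cong\cF$ in $\cC_y$.
\end{proof}

\begin{theorem}\label{transport}
A path in $\fU$ from $y$ to $y'$ gives an equivalence $\Sh_{K_y}\to\Sh_{K_{y'}}$ of dg categories that commutes with translations by $2\pi M$. Homotopic paths give isomorphic functors of homotopy categories, compatibly with these translations.

If the path consists of maps $y_{\cP,x}$ and their limits, and $Q$ is a cell of $\cP$, then the equivalence extends the one given by the restriction of the path to $Q$.
\end{theorem}
\begin{proof}
Fix $y$ and a small $\epsilon$. Let $L\subset M_\R\times C$ be the set where $W/|p|$ is within $\epsilon$ of the interval $[c(y)/2,1]$. Since $c$ is lower semicontinuous, for all $y'$ near $y$ the set $L$ contains $K_{y'}$ and lies in the sector of $y'$. The full subcategory $\cC_L\subset\cC_{y'}$ of sheaves with microsupport in $L$ does not depend on $y'$. By Proposition \ref{skeleton}, every $\Sh_{K_{y'}}\to\cC_L$ is an equivalence.

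This identifies the categories $\Sh_{K_{y'}}$ for all $y'$ near $y$, in a transitive way that does not depend on $L$. Subdividing paths and homotopies, we obtain the transport and its homotopy invariance.

For $\cF\in\Sh_L$ and $\cG\in\Sh_{K_{y'}}$ we have $\Hom(\iota^*_{K_{y'}}T_{-1/2}\cF,\cG)=\Hom_{\cC_L}(\cF,\cG)$. So each step of the transport is the dg functor $\iota^*_{K_{y'}}T_{-1/2}$, which commutes with translations by $2\pi M$.

For the last claim, note that $c(y|_Q)\ge c(y)$, and so $K_{y|_Q}\subset K_y$. The transport for $Q$ is then defined by isomorphisms in a full subcategory of $\cC_L$.
\end{proof}

\section{Equivalences of derived categories}\label{equiv}

In this section, we translate Theorem \ref{transport} into algebraic geometry. Let $\TT=N\otimes\C^*$. For a subfan $\Sigma$ of a triangulation, let $D_\TT(\Sigma)$ be the derived category of $\TT$-equivariant quasi-coherent sheaves on $\PP_\Sigma$. For $a\in\Z^n$ we write $\cO(a)=\cO(\sum a_iD_i)$.

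\smallskip
The set $K_{y_\Sigma}$ is
\[
\Lambda_\Sigma=\bigcup_{\sigma\in\Sigma}\{\theta:\langle\theta,v_i\rangle\in2\pi\Z\text{ for }i\in\sigma\}\times\sigma.
\]
The coherent-constructible correspondence \cite{FLTZ,Kuw}, lifted from the torus $M_\R/2\pi M$ to $M_\R$, is an equivalence $D_\TT(\Sigma)\cong\Sh_{\Lambda_\Sigma}$. The sheaf attached to $\mathcal E$ has the stalks
\begin{equation}\label{stalk}
R\Gamma\big(\PP_\Sigma,\mathcal E\otimes\cO(a)\big)^\TT,\qquad a_i=-\lfloor\langle\theta,v_i\rangle/2\pi\rfloor.
\end{equation}
Twists by characters correspond to translations by $2\pi M$. The direct image from the open substack given by a subfan corresponds to the inclusion of categories of sheaves.

Thus a path in $\fU$ from $y_\Sigma$ to $y_{\Sigma'}$ gives an equivalence $\Phi:D_\TT(\Sigma)\to D_\TT(\Sigma')$ that is linear over the representations of $\TT$. By \cite{BFN} it has a $\TT$-equivariant kernel on $\PP_\Sigma\times\PP_{\Sigma'}$. If $j$ is the inclusion of the open substack given by a cell $Q$ as in Theorem \ref{transport}, then $\Phi j_*\cong j_*\Phi_Q$. Passing to adjoints gives
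\begin{equation}\label{local}
j^*\Phi\cong\Phi_Q\,j^*.
\end{equation}
The transport fixes constant sheaves, so $\Phi$ is always the identity over the dense torus.

\begin{lemma}\label{kernel}
Let $\Phi$ be an autoequivalence of $D_\TT(\Sigma)$ with an equivariant kernel, and let $j$ be the open embedding given by a subfan $\Sigma^\circ$. Suppose that for each $\sigma\in\Sigma^\circ$ we have $j_\sigma^*\Phi\cong j_\sigma^*$ on homotopy categories, compatibly with twists by characters. Then $j^*\Phi$ and $j^*$ have isomorphic kernels.
\end{lemma}
\begin{proof}
The stack $\PP_\Sigma$ is a quotient of an open subset of $\Spec S$, where $S$ is the Cox ring. The direct image to $\Spec S$ is fully faithful. It turns the kernel of $j_\sigma^*\Phi$ into the graded $S$-module $\bigoplus_aj_\sigma^*\Phi(\cO(a))$, together with its identifications under twists by characters. By assumption this module is in cohomological degree zero and is isomorphic to the one for $j_\sigma^*$. So the kernels agree over each chart of the target. Their equivariant automorphisms are constants. We normalize the isomorphisms over the dense torus, and then they glue.
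\end{proof}

In particular, the kernel of $\Phi$ depends only on the homotopy class of the path.

\smallskip
Let $\Sigma_+$ and $\Sigma_-$ be adjacent triangulations, and let $\cP$ be the subdivision on the wall between them. There is a primitive relation $\sum l_iv_i=0$ such that each cell of $\cP$ is either linearly independent or has $l$ as its only relation. Put $\eta=\frac12\sum|l_i|$ and choose $\alpha$ with $0<\langle l,\alpha\rangle<\pi$. The \emph{path across the wall} first follows $y_{\Sigma_+,t\alpha}$ for $0\le t\le1$. It then follows $y_{\cP,x}$ with $\arg x=\alpha$ to $y_{\Sigma_-,\alpha}$, and returns along $y_{\Sigma_-,t\alpha}$. It lies in $\fU$, because a value of $y$ proportional to $l$ would force $\langle l,\alpha\rangle\in\pi\Z$. By uniform convergence it is homotopic to a path of nondegenerate parameters from $x_{\Sigma_+}$ to $x_{\Sigma_-}$.

\begin{proposition}\label{generators}
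The loop $y_{\Sigma,2\pi te_k}$ gives the tensor product with $\cO(-D_k)$. The path across a wall gives the window equivalence for the weights in $(-\eta/2,\eta/2]$.
\end{proposition}
\begin{proof}
For $\sigma\in\Sigma$ choose $m\in M_\R$ with $\langle m,v_i\rangle=\delta_{ik}$ for $i\in\sigma$. Over $\sigma$ the loop is the translation by $-2\pi tm$. By Lemma \ref{isotopy} the transport is the translation by $-2\pi m$, which is the twist by $\cO(-D_k)$ by \eqref{stalk}. Now apply \eqref{local} and Lemma \ref{kernel}. (The analogous statement for Fukaya--Seidel categories is due to Hanlon \cite{Hanl}.)

Over a linearly independent cell of $\cP$, the path across the wall is a contractible loop. Let $Q$ be a cell that contains the support of $l$, and let $-\eta/2\le\langle l,a\rangle<\eta/2$. Then $|t\langle l,\alpha\rangle+2\pi\langle l,a\rangle|\le\pi\eta$ for $0\le t\le1$. So we can choose $\theta_t$ continuously with
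\[
\langle\theta_t,v_i\rangle+t\alpha_i+2\pi a_i\in[\pi/2,\,3\pi/2]\qquad\text{for all }i\in Q.
\]
Along the whole path, $\operatorname{Re}W(\theta_t,p)\le0$ for $p$ in the cone over $Q$. Hence admissible sheaves with microsupport over this cone are locally constant near the points $\theta_t-c\deg$ for $0\le c\le1$. The stalk at $\theta_t$ is therefore a functor on the categories $\cC_L$ for $Q$, and it is preserved by transport. By \eqref{stalk} this means that $\Phi_Q(\cO(-a))\cong\cO(-a)$. These line bundles form the tilting bundle of the window on both sides, and $\Phi_Q$ is the identity over the dense torus. This characterizes the window equivalence.
\end{proof}

\begin{proposition}\label{descent}
Each $\Phi$ induces an equivalence $\cD_\Sigma\to\cD_{\Sigma'}$, compatibly with composition. Suppose that $\Phi$ satisfies the hypothesis of Lemma \ref{kernel}, and that $\PP_{\Sigma^\circ}$ contains all critical points of $g$. Then the induced autoequivalence is the identity.
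\end{proposition}
\begin{proof}
Let $\mathcal K$ be the kernel of $\Phi$, or of $j^*\Phi$ for a toric open embedding $j$. We view it as a $\C^*$-equivariant object. Since $\Phi$ is invertible, $R\operatorname{End}(\mathcal K)$ is the Hochschild cohomology of the target. It has no negative cohomology, and its $H^0$ embeds in the functions on the dense torus. As $\Phi$ is the identity there, the function $s=g\otimes1-1\otimes g$ acts on $\mathcal K$ by zero.

A lift of $\mathcal K$ to the fiber product over $\mathbb A^1$ is the same as a map of graded dg $\C[s]$-algebras $\C\to R\operatorname{End}(\mathcal K)$. Because negative cohomology vanishes, these are just the maps to $H^0$. So there is exactly one lift. In other words, our functors are linear over $[\mathbb A^1/\C^*]$ in a unique way, and isomorphisms of kernels respect this structure.

Base change to the origin gives equivalences of the quasi-coherent derived categories of $[g^{-1}(0)/\C^*]$. They preserve compact objects, which are the perfect complexes. They commute with the direct image to $[\PP_\Sigma/\C^*]$, so they also preserve bounded coherent complexes. This proves the first claim. The second follows because restriction to a neighborhood of the singular locus does not change the category of singularities \cite{Or,Hi}.
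\end{proof}

\section{Duality of vanishing cycles}\label{duality}

In this section, we compare the critical points of two functions on dual toric stacks. The notation is local to the section.

\smallskip
Let $K\subset\bar N_\R$ and $K^\vee\subset\bar M_\R$ be dual pointed rational cones. Let $f$ be a function on $\Spec\C[K\cap\bar N]$ and $g$ a function on $\Spec\C[K^\vee\cap\bar M]$. We assume that each of them vanishes at the vertex, has a monomial on every ray, and is nondegenerate on the compact faces of its Newton polyhedron. We also assume that zero is a regular value of its restriction to each orbit of positive dimension.

Choose a regular lattice triangulation of the Newton boundary of $f$, that is, of the union of these compact faces. It defines a stacky fan $\Xi$ that subdivides $K$, and $g$ is a function on $\PP_\Xi$. For $\gamma\in\operatorname{Box}(\Xi)$ let $P_\gamma$ be the coarse space of the twisted sector. We define the orbifold vanishing cohomology
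\[
V(\Xi,g)=\bigoplus_\gamma H^*\big(\text{core of }P_\gamma,\ \phi_g\Q\big),
\]
where $\phi_g$ is the vanishing cycle functor. In the same way, a triangulation of the Newton boundary of $g$ gives $\Xi^\vee$ and $V(\Xi^\vee,f)$.

The next statement is a local analog of the formula for stringy cohomology in \cite{BM}. See \cite{HaL} for a related global duality.

\begin{proposition}\label{dual}
We have $\dim V(\Xi,g)=\dim V(\Xi^\vee,f)$.
\end{proposition}
\begin{proof}
For a face $\kappa$ of $K$, let $\kappa^*$ be the dual face and $O_\kappa$ the orbit in $\Spec\C[K^\vee\cap\bar M]$. Let $IC_\kappa$ be the intersection complex of its closure, normalized to be $\Q$ on $O_\kappa$. Its stalks are in even degrees. Let $e(\kappa,\kappa')$ be the dimension of the stalk on $O_{\kappa'}$. Let $\operatorname{vol}(\kappa)$ be the normalized volume of the part of $\kappa$ under the Newton boundary of $f$, with $\operatorname{vol}(0)=1$. We use the same notation for faces of $K^\vee$, with $g$ in place of $f$.

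By the toric decomposition theorem \cite{dCMM}, the direct image of $\bigoplus_\gamma\Q_{P_\gamma}$ is a sum of even shifts of the $IC_\kappa$. Let $\ell(\kappa)$ be the total multiplicity of $IC_\kappa$. The Euler characteristic of the fiber of $P_\gamma$ over a point of $O_\kappa$ is the number of maximal cones of $\Xi|_\kappa$ that contain $\gamma$. Summing over $\gamma$, we get
\begin{equation}\label{vol}
\operatorname{vol}(\kappa)=\sum_{\kappa'\le\kappa}\ell(\kappa')\,e(\kappa',\kappa).
\end{equation}

By the regularity assumption, the shifted perverse sheaf $\phi_gIC_\kappa$ is supported at the vertex. So it sits in one degree, and its dimension is its Euler characteristic up to sign. For $\kappa'\ne K$, the part of the Milnor fiber of $g$ in $O_{\kappa'}$ has Euler characteristic $(-1)^{\dim\kappa'^*-1}\operatorname{vol}(\kappa'^*)$. This is the Kouchnirenko--Varchenko formula in the form of \cite{MT}. Using \eqref{vol} for $K^\vee$, we obtain
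\begin{align*}
\pm\dim\phi_gIC_\kappa&=\sum_{\kappa'\ge\kappa}(-1)^{\dim\kappa'}e(\kappa,\kappa')\operatorname{vol}(\kappa'^*)\\
&=\sum_{\kappa''\ge\kappa}\ell(\kappa''^*)\sum_{\kappa\le\kappa'\le\kappa''}(-1)^{\dim\kappa'}e(\kappa,\kappa')\,e(\kappa''^*,\kappa'^*).
\end{align*}
The numbers $e$ are the values at one of the toric $g$-polynomials of intervals of the face poset and of their duals. By Stanley's inversion formula \cite[Corollary 8.3]{St}, the inner sum vanishes unless $\kappa''=\kappa$. Hence $\dim\phi_gIC_\kappa=\ell(\kappa^*)$. Vanishing cycles commute with proper direct images, so
\[
\dim V(\Xi,g)=\sum_\kappa\ell(\kappa)\,\ell(\kappa^*).
\]
The right side is symmetric.
\end{proof}

A nonzero sheaf of vanishing cycles can have zero cohomology. The next lemma rules this out when $g$ has degree one. It is here that we use $\deg^\vee$.

\begin{lemma}\label{nonzero}
Suppose that some $\nu\in\bar N$ equals one on all exponents of $g$. If $g$ has a critical point on the core of $\PP_\Xi$, then $V(\Xi,g)\ne0$.
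\end{lemma}
\begin{proof}
The action of $\C^*$ through $\nu$ contracts the affine cone to its vertex. So the summand of $V(\Xi,g)$ for $\gamma$ is, up to a shift, the relative cohomology $H^*(P_\gamma,P_\gamma\cap g^{-1}(1))$.

The critical points in the core form a compact invariant set, so one of them, say $q$, is fixed by $\C^*$. Let $\sigma\in\Xi$ be the cone of its orbit, with generators $b_i$. Then $\nu=\sum_{i\in\sigma}\nu_ib_i$ with $\nu_i\in\Q$. We take the sector $\gamma=\sum\{\nu_i\}b_i$, where the braces denote fractional parts. In the orbifold chart at $q$, the coordinate $z_i$ has weight $\nu_i$, and the coordinates along the orbit have weight zero. The sector is given by $z_i=0$ for $\nu_i\notin\Z$. So all coordinates on $P_\gamma$ have integer weights.

Let $S\subset P_\gamma$ be the closure of the set of points that tend to $q$ as $t\to0$. Its coordinates near $q$ have positive integer weights. Since $g$ has weight one, its restriction to $S$ is linear in them. Since $q$ is critical, $g$ vanishes on $S$.

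Let $R\subset P_\gamma$ be the toric subvariety given by $z_i=0$ for $\nu_i>0$. Its general point has a limit as $t\to\infty$, so $R$ lies in the core and is compact. The varieties $S$ and $R$ have complementary dimensions and are transversal at $q$. They meet nowhere else. Indeed, the moment map of an equivariant projective embedding is larger on $S\setminus\{q\}$ than at $q$, and on $R$ it is at most its value at $q$.

Therefore the class in $H^*(P_\gamma,\Q)$ dual to $S$ is nonzero. It restricts to zero on $g^{-1}(1)$, so the relative cohomology is nonzero.
\end{proof}

\begin{corollary}\label{smooth}
Let $\nu$ be as above. If $f$ has no critical points on the core of $\PP_{\Xi^\vee}$, then $g$ has no critical points on the core of $\PP_\Xi$.
\end{corollary}
\begin{proof}
In a chart, a twisted sector is the fixed locus of a finite order automorphism that preserves $f$. A critical point of $f$ on the sector is therefore a critical point on the chart. So $V(\Xi^\vee,f)=0$, and we apply Proposition \ref{dual} and Lemma \ref{nonzero}.
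\end{proof}

\section{Proof of the monodromy conjecture}\label{proof}

In this section, we prove Theorem \ref{main}. Let $U\subset U^{sm}$ be the set of nondegenerate $x\in(\C^*)^n$. It maps to $\fU$, and $x_\Sigma$ is joined to $y_\Sigma$ by letting $s\to\infty$. Propositions \ref{generators} and \ref{descent} give the statement of Conjecture \ref{conj} with $U$ in place of $U^{sm}$.

\smallskip
{\bf Notations.} For a set $Q$ of indices, let $\nabla_Q\subset\C^n$ be the closure of the set of $x$ for which $\sum_{i\in Q}x_i\chi^{v_i}$ has a critical point $z$ in the torus. It is irreducible. If it is a hypersurface, its conormal vector at a general point is $(z^{v_i})_{i\in Q}$, see \cite{GKZ}. So in this case $\nabla_Q$ determines $Q$. The complement of $U$ is the union of the coordinate hyperplanes and of the $\nabla_F$ for nonzero faces $F$. If $F=\{k\}$ is a ray, then $\nabla_F=\{x_k=0\}$.

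\smallskip
{\bf Main idea.} The map $\pi_1(U)\to\pi_1(U^{sm})$ is onto. Its kernel is normally generated by the meridians of those hypersurfaces in the complement of $U$ that meet $U^{sm}$. We have to show that these meridians act trivially, and we may replace them by freely homotopic loops in $\fU$. We will find a triangulation in which the monodromy is supported away from the critical points of $g$.

\smallskip
Let $F$ be a nonzero face such that $\nabla_F$ is a hypersurface meeting $U^{sm}$. Then $F\ne C$. Let $\bar N=N/(N\cap\R F)$, and let $K$ and $\bar v_i$ be the images of $C$ and $v_i$. The dual cone $K^\vee$ is the face $F^*$ of $C^\vee$. Let $\cP$ be the subdivision with heights
\begin{equation}\label{heights}
\psi_i=0\quad(i\in F),\qquad\psi_i=-1+\epsilon_i\quad(i\notin F),
\end{equation}
where $\epsilon$ is a small multiple of a generic vector.

The face $F$ is a cell. The cells that contain it come from linear functions $\lambda$ on $\bar N$ with $\lambda(\bar v_i)\ge1-\epsilon_i$ for all $i\notin F$. So they have the form $F\cup\sigma$, where $\sigma$ runs over a regular triangulation $\Xi$ of the Newton boundary of the points $\bar v_i$, $i\notin F$. Let $\Sigma$ be a triangulation that refines $\cP$. Let $\Sigma^\circ$ consist of its cones that do not meet the relative interior of $F$. Each of them lies in a cell of $\cP$ that does not contain $F$.

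\smallskip
{\bf Step 1.} We locate the critical points of $g$.

\begin{lemma}\label{crit}
All critical points of $g$ on $\PP_\Sigma$ lie in $\PP_{\Sigma^\circ}$.
\end{lemma}
\begin{proof}
Let $\bar g$ be the part of $g$ on $F^*$, and let $\Xi^\vee$ be the restriction of $\Sigma^\vee$ to $F^*$. Take a general point $x\in\nabla_F$, so that $x\in U^{sm}$. The function $f_x$ has a critical point $z$ on the orbit $O$ of $\Spec\C[C\cap N]$ given by $F$.

A splitting of $N\to\bar N$ identifies an open substack of $\PP_{\Sigma^\vee}$ with $O\times\PP_{\Xi^\vee}$. The restriction $\bar f$ of $f_x$ to $\{z\}\times\PP_{\Xi^\vee}$ is a general combination of the monomials $\chi^{\bar v_i}$ with $i\notin F$. At the points of the core of this slice, the derivatives of $f_x$ along $O$ vanish. Since $x\in U^{sm}$, the function $\bar f$ has no critical points there. We apply Corollary \ref{smooth} with $\nu$ equal to the image of $\deg^\vee$. It shows that $\bar g$ has no critical points on the core of $\PP_\Xi$.

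Since $g$ is nondegenerate, its critical points lie in the core of $\PP_\Sigma$. A point of this core outside $\PP_{\Sigma^\circ}$ lies in the chart of a maximal cone $\sigma'\cup\sigma$ with $\sigma'\subset F$ and $\sigma\in\Xi$. Write its coordinates as $(z',z'')$. The indices of the vanishing coordinates of $z'$ lie in no proper face of $F$. So each monomial of $g$ outside $F^*$ vanishes identically on $\{z'\}\times\C^\sigma$. Hence $g=\bar g$ on this slice, which is a chart of $\PP_\Xi$, and $z''$ lies in the core. So the point is not critical.
\end{proof}

{\bf Step 2.} We treat the coordinate hyperplanes. Use the heights \eqref{heights} with $\{k\}$ in place of $F$. They define a triangulation $\Sigma$ that does not change when $\psi_k$ is increased. The Newton polytope of the principal determinant is the secondary polytope \cite{GKZ}. So the disc bounded by the loop that rotates $x_k$ at $x_\Sigma$ leaves $U$ only at $x_k=0$, and this loop is a meridian. By Proposition \ref{generators} it acts by $\cO(-D_k)$.

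If $v_k$ is not on a ray of $C$, then $\Sigma$ does not use $v_k$, and this bundle is trivial. If $F=\{k\}$ is a ray and $\nabla_F$ meets $U^{sm}$, then the bundle is trivial on $\PP_{\Sigma^\circ}$. The action on $\cD_\Sigma$ is then trivial by Lemma \ref{crit} and Proposition \ref{descent}.

\smallskip
{\bf Step 3.} Now suppose that $F$ is not a ray. Let $\mathbb D\subset(\C^*)^n$ be a small closed disc transversal to $\nabla_F$ at a general point. We may assume that it misses $\nabla_Q$ for all $Q\ne F$. The maps $y_{\cP,x}$ with $x\in\partial\mathbb D$ form a loop $\mu$ in $\fU$.

\begin{lemma}\label{meridian}
The loop $\mu$ is freely homotopic in $\fU$ to a meridian of $\nabla_F$ in $U$.
\end{lemma}
\begin{proof}
For large $s$, the loop $\mu$ is homotopic to the boundary of the disc $\mathbb De^{-s\psi}$. This disc meets $\nabla_F$ once and transversally, because $\psi$ vanishes on $F$. We have to show that none of its points is degenerate on another face.

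Otherwise there are a face $F'\ne F$, a sequence $s\to\infty$, and points of these discs that are degenerate on $F'$. They give vectors $y$ with support $F'$ such that
\[
\sum_i|y_i|=1,\qquad\sum_iy_iv_i=0,\qquad\log|y_i|=\langle u,v_i\rangle-s\psi_i+O(1)\quad(i\in F'),
\]
for some $u\in M_\R$ depending on $s$. We pass to a subsequence along which $y$ converges. The limit is a value of $y_{\cP,x}$ for some $x\in\mathbb D$, and it satisfies the same relation. So its support is $F$. Hence $F'\supsetneq F$, and $\langle u,v_i\rangle$ is bounded for $i\in F$.

Write $\max_{i\notin F}|y_i|=e^{-t}$, so that $t\ge0$. A limit of $(e^ty_i)_{i\notin F}$ is a nonzero relation among the $\bar v_i$. Its support contains the support of a minimal primitive integer relation $\sum l_i\bar v_i=0$. For these indices $\log|y_i|=-t+O(1)$. Since $\sum l_iv_i\in\R F$, the number $\langle u,\sum l_iv_i\rangle$ is bounded. This means that
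\[
-(t+s)\sum_il_i+s\sum_il_i\epsilon_i
\]
is bounded. There are only finitely many minimal relations. If $\sum l_i\ne0$, boundedness contradicts the smallness of $\epsilon$. If $\sum l_i=0$, it contradicts the genericity of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to show that $\mu$ acts trivially. The set of $x$ with $y_{\cP,x}\in\fU$ is Zariski open, hence connected, and $y_\Sigma$ is a limit of such maps. We join $y_\Sigma$ to $\mu$ by a path of such maps and obtain a loop based at $y_\Sigma$. Let $\Phi$ be its autoequivalence.

Let $Q$ be a cell that does not contain $F$. The restriction of $y_{\cP,x}$ to $Q$ is nondegenerate for all $x\in\mathbb D$. So the restriction of our loop to $Q$ is contractible, and $\Phi_Q$ is the identity. By \eqref{local}, the hypothesis of Lemma \ref{kernel} holds for $\Sigma^\circ$. By Lemma \ref{crit} and Proposition \ref{descent}, $\Phi$ acts trivially on $\cD_\Sigma$.
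\end{proof}

\section{Future directions}\label{future}

For a single wall, Han \cite{Han} matched the action of the flop functor on $K$-theory with the analytic continuation of Gamma series. We expect that characteristic cycles of the sheaves in Section \ref{sheaves} will give such a comparison for all paths. It would also be interesting to include the non-polynomial deformations of $Y_x$, and to describe the kernel and the image of $\pi_1(U^{sm})\to\operatorname{Aut}D^b(X)$.

\end{document}
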